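\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\pr}{par}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\nub}{nub}
\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}
\def\QQ{\mathbb Q}
\def\SS{\mathscr S}

\title[Local growth and higher flat-rank]{A growth characterisation of higher rank simple algebraic groups among totally disconnected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

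\begin{document}

\begin{abstract}
Let $G$ be a non-discrete, compactly generated, topologically simple, totally disconnected, locally compact group having an abelian subgroup of flat-rank two. It is shown that $G$ is a simple algebraic group over a local field if and only if the order of the permutation group induced by a vertex stabiliser on the ball of radius $n$ in a Cayley--Abels graph is at most exponential in $n$. No building, field or representation is assumed to be present, and there is no restriction on the characteristic. The field is recovered from the action of the flat subgroup on its root groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A connected, locally compact, simple group is a Lie group, and it acts on a symmetric space. Totally disconnected simple groups are much more varied. The class $\SS$ of non-discrete, compactly generated, topologically simple, totally disconnected, locally compact groups contains the isotropic simple algebraic groups over non-archimedean local fields, but also Kac--Moody groups, Neretin groups and uncountably many groups acting on trees. A basic problem is to say what distinguishes the algebraic groups within~$\SS$, see~\cite{CW}.

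The scale function and flat groups were introduced by Willis~\cite{Wi94,Wi04} as substitutes for eigenvalues and split tori. M\"oller~\cite{Mo} associated a tree with a single element, and Praeger, Ramagge and Willis~\cite{PRW} associated $P$-graphs with a flat group of higher rank, as pieces of a geometry that should generalise the Bruhat--Tits building. It is natural to ask when a flat group of higher rank forces the ambient group to be algebraic, so that the geometry is a Bruhat--Tits building. Some further condition is needed, because the Neretin groups have flat subgroups of every finite rank.

Our answer is a counting condition. Let $\ell(n)$ be the logarithm of the order of the group induced by a vertex stabiliser on the ball of radius $n$ in a Cayley--Abels graph. This function is at least linear for every group in $\SS$. It is linear for algebraic groups and exponential for the automorphism group of a regular tree. Our main result, Theorem~\ref{thm:main}, is that \emph{a group in $\SS$ which has an abelian subgroup of flat-rank two, and for which $\liminf\ell(n)/n$ is finite, is a simple algebraic group over a local field}. In the spirit of Gromov's theorem on polynomial growth, a bound on growth is thus turned into linearity. Groups of flat-rank at most one are not treated.

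Earlier characterisations start from more structure. Caprace and Stulemeijer~\cite{CS}, building on Pink~\cite{Pi}, proved that a group in $\SS$ with a linear open subgroup is algebraic. Caprace and Monod~\cite{CM} assume an action on a CAT(0) space. Wesolek~\cite{We} treats groups locally of finite rank, and Caprace and De Medts~\cite{CD} treat groups acting on trees with closed, torsion-free contraction groups. These last two results concern characteristic zero, where a continuous additive map is automatically linear. The main difficulty here is characteristic $p$, where that is false and the field has to be constructed.

Several ideas in the proof have known origins. We rely on the local structure theory of Caprace, Reid and Willis~\cite{CRW} and on the nilpotence theorem of Gl\"ockner and Willis~\cite{GW21}. The argument in section~\ref{sec:highest} is modelled on highest weight theory. That two independent commuting automorphisms force maps to be algebraic is a principle familiar from dynamics, see~\cite{KS}, and Lemma~\ref{lem:degree} is a relative of Kronecker's theorem on Hankel matrices of finite rank.

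The paper is organised as follows. Section~\ref{sec:example} illustrates the method in an example, and section~\ref{sec:background} states the results that we quote. In section~\ref{sec:growth} the growth condition is used to construct a locally compact module that replaces the Lie algebra. Section~\ref{sec:highest} finds a highest weight subgroup in this module, and section~\ref{sec:field} gives that subgroup the structure of a vector space over a local field. The main theorem is proved in section~\ref{sec:main}. Section~\ref{sec:questions} contains remarks and questions.

\section{A motivating example}\label{sec:example}

\begin{example}
Let $k=\FF_p((t))$ with $p\ne3$, let $G=\mathrm{PSL}_3(k)$, and let $C_N$ be the congruence subgroup of level $N$. The stabiliser of a ball of radius $n$ contains $C_{cn}$ for some constant $c$, so $\ell$ is linear. For $N\ge 3j$, the group $C_{N-j}/C_{N+j}$ is isomorphic to $t^{-j}\mathfrak{sl}_3(\FF_p[[t]])/t^{j}\mathfrak{sl}_3(\FF_p[[t]])$. Letting first $N$ and then $j$ tend to infinity recovers the $G$-module $\mathfrak{sl}_3(k)$. This limit can be formed in any group for which $\ell$ is linear, but it produces only an additive group, with no scalars.

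To find the scalars, consider the action of one root group on another. It is given by the map $B(x,y)=xy$ from $k\times k$ to $k$, which is equivariant under a diagonal subgroup $A\cong\ZZ^2$. For a continuous additive map $\psi\colon k\to k$, the function $\psi\circ B$ has the form $f(x)g(y)$ exactly when $\psi$ is a multiple of a field embedding, and then $\psi$ is an eigenvector for~$A$. The first of these conditions does not mention $A$, and so it is preserved by every symmetry of $B$. This is the mechanism that will make the Levi subgroup act linearly.
\end{example}

\section{Background material and notation}\label{sec:background}

Topological groups in this paper are second countable, totally disconnected and locally compact. Local fields are non-archimedean. If $N$ acts on an abelian group $X$ and $Y\le X$, then $[N,Y]$ is the closed subgroup generated by all $ny-y$. The action is \emph{nilpotent} if iterating this operation on $X$ leads to $0$.

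\subsection{Tidy subgroups and contraction groups}

Let $a$ be an automorphism of $H$. The \emph{scale} $s(a)$ is the least value of $|aU:aU\cap U|$ over compact open subgroups $U$, and $U$ is \emph{tidy} for $a$ if it attains this value. Put
\[
\con(a)=\{x\mid a^nx\to1\},\qquad \pr(a)=\{x\mid (a^nx)_{n\ge0}\text{ is relatively compact}\},
\]
and $\lev(a)=\pr(a)\cap\pr(a^{-1})$. The intersection of all tidy subgroups is $\nub(a)$. A subscript indicates the ambient group when necessary, and elements act by conjugation.

\begin{proposition}[\cite{Wi94,Wi01,BW}]\label{prop:tidy}
\begin{enumerate}[(i)]
\item If $U$ is tidy for $a$, then it is tidy for $a^{-1}$, $a(U\cap\pr(a))\le U$, and
\[U=(U\cap\con(a^{-1}))(U\cap\lev(a))(U\cap\con(a)).\]
\item $\con(a)$ is normal in the closed subgroup $\pr(a)$, and $\nub(a)=\overline{\con(a)}\cap\lev(a)$ is the closure of $\con(a)\cap\pr(a^{-1})$. Moreover, $\con(a)$ is closed if and only if $\nub(a)=1$, if and only if there are arbitrarily small tidy subgroups.
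\item If $s(a^{-1})>1$, then $\con(a)\ne1$. If $D$ is closed, normal and $a$-invariant, then $\con_H(a)$ maps onto $\con_{H/D}(a)$.
\end{enumerate}
\end{proposition}

We say that $a$ \emph{contracts} $H$ if $\con(a)=H$.

\begin{proposition}[\cite{GW10,GW21}]\label{prop:GW}
Suppose that $a$ contracts $H$.
\begin{enumerate}[(i)]
\item If $P\le H$ is compact and $aP\le P$, then $\bigcup_n a^{-n}P$ is closed and $P$ is open in it. Hence continuous equivariant homomorphisms between such groups have closed image and are open onto their image. Chains of closed $a$-invariant subgroups have bounded length.
\item If $H$ is locally pro-$p$, then it is nilpotent. If it is also abelian, then it is the direct sum of a closed subgroup of finite exponent and a finite-dimensional $\QQ_p$-space.
\end{enumerate}
\end{proposition}

\subsection{Flat groups of rank two}

Let $A\cong\ZZ^2$ act on $H$. By~\cite{Wi04} there is a subgroup $U$ tidy for every element of $A$, and
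\begin{equation}\label{eq:willis}
U=U_0U_1\cdots U_q,
\end{equation}
where each $U_j$ is a compact subgroup invariant under some non-trivial element of $A$. The action has \emph{flat-rank two} if $s(a)s(a^{-1})>1$ for all $a\neq 1$.

Suppose now that $\nub(a)=1$ for all $a\in A$. For a surjective homomorphism $\alpha\colon A\to\ZZ$ put $H^\alpha=\lev(b)\cap\con(a)$, where $b$ generates $\ker\alpha$ and $\alpha(a)>0$. This closed subgroup does not depend on the choice of $a$ and $b$. If it is non-trivial, then $\alpha$ is a \emph{weight} of $H$. Call $a$ \emph{regular} if no weight vanishes on it. In this setting Willis's decomposition takes the following form.

\begin{proposition}[\cite{Wi04,Re}]\label{prop:roots}
There are finitely many weights, and there are arbitrarily small subgroups $U$ tidy for $A$. For such $U$ put $U_\alpha=U\cap H^\alpha$ and $M=\bigcap_{a\in A}aU$. Then $U\cap\con(a)$ is the product, in angular order, of the $U_\alpha$ with $\alpha(a)>0$. If $g$ is regular, then $U\cap\lev(g)=M$. If $b\ne1$ and $\alpha(b)=0$, then $U\cap\lev(b)=U_{-\alpha}MU_\alpha$.
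\end{proposition}

Small tidy subgroups exist because the nub of $A$ is a product of nubs of its elements~\cite{Re}. The product formulas follow from Willis's decomposition by applying Proposition~\ref{prop:tidy}(i) successively to the generators of the kernels of the weights. The factors there are unique and depend continuously on the element, so this process respects $\con(a)$ and $\lev(a)$ for each $a\in A$.

The proposition applies whenever some element of $A$ contracts $H$, because $H$ then has no non-trivial compact $A$-invariant subgroup.

\subsection{Locally normal subgroups and linear groups}

A subgroup is \emph{locally normal} if its normaliser is open.

\begin{theorem}[{\cite[Theorems A and J]{CRW}}]\label{thm:CRW}
Let $G\in\SS$.
\begin{enumerate}[(i)]
\item No non-trivial locally normal subgroup is finite or soluble.
\item Either any two non-trivial closed locally normal subgroups meet non-trivially, or there are arbitrarily large families of pairwise commuting, non-trivial, compact, locally normal subgroups.
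\end{enumerate}
\end{theorem}

In the second case of (ii) the centraliser lattice is non-trivial. It is then an infinite Boolean algebra, because $G$ acts faithfully on it.

An \emph{algebraic} group will mean $S=\mathbf G(k)/Z$, where $\mathbf G$ is simply connected and absolutely almost simple over a local field $k$, and $Z$ is the centre of $\mathbf G(k)$. A profinite group is \emph{standard} if it is isomorphic to a compact open subgroup of such an $S$.

\begin{theorem}\label{thm:Pink}
\begin{enumerate}[(i)]
\item \cite[Corollary 0.5]{Pi} Let $\Gamma$ be a compact linear group over a local field, with soluble radical $R$. Then $\Gamma/R$ has closed normal subgroups $\Gamma_2\le\Gamma_1$ such that $\Gamma_1$ is open, $\Gamma_1/\Gamma_2$ is abelian, and $\Gamma_2$ has an open subgroup that is a finite direct product of standard groups.
\item \cite{Pi,BEW,CS} Standard groups are hereditarily just infinite and not virtually abelian. Every isomorphism between compact open subgroups of $S$ extends uniquely to an automorphism of $S$.
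\item \cite{Pr,BG} Proper open subgroups of $S$ are compact, and continuous homomorphisms from $S$ to locally compact groups have closed image.
\end{enumerate}
\end{theorem}

\section{Simple groups of linear local growth}\label{sec:growth}

Let $G\in\SS$. Fix a Cayley--Abels graph with base vertex $o$, and put $|h|=d(o,ho)$. Let $K_n$ be the pointwise stabiliser of the ball of radius $n$ about $o$, and $K=K_0$. Choose a finite set $\Sigma\subset G$ such that $\Sigma o$ is the set of neighbours of $o$.

\begin{definition}
Put $\ell(n)=\log|K:K_n|$. The group $G$ has \emph{linear local growth} if $\liminf\ell(n)/n<\infty$.
\end{definition}

Any two Cayley--Abels graphs are equivariantly quasi-isometric, so this does not depend on the graph. \emph{Until section~\ref{sec:main} we assume that $G$ has linear local growth and that $A\cong\ZZ^2$ is a subgroup of flat-rank two.}

\subsection{Consequences of simplicity}

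A \emph{filtered $G$-group} is a group $X$ on which $G$ acts by topological automorphisms, with a neighbourhood base $X_0>X_1>\cdots$ of $K$-invariant, compact, open, normal subgroups of $X_0$ satisfying
\begin{equation}\label{eq:filtered}
X_{j+1}=X_j\cap\bigcap_{s\in\Sigma}sX_j,\qquad hX_j\le X_{j-|h|}\quad(j\ge|h|).
\end{equation}
The action need not be continuous in the $G$-variable. The group $G$, with the subgroups $K_j$, is an example: if $K_j=K_{j+1}$, then $K_j$ would be normal in $G$.

Every non-trivial element of $K$ is conjugate to an element of $K\setminus K_1$, since it fixes one end of some edge and moves the other.

\begin{lemma}\label{lem:uniform}
Let $F\subset G$ be finite. There are $m\ge1$ and a finite set $\mathcal B\subset G$ such that, for every $x\in K\setminus K_1$, each element of $F$ has the form $x_1\cdots x_{m'}k$ with $m'\le m$, $k\in K$, $x_i=b_ix^{\pm1}b_i^{-1}$ and $b_i\in\mathcal B$.
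\end{lemma}

\begin{proof}
The normal closure of $x$ is dense, so such expressions exist for each $x$. Since $K$ is open, the same $b_i$ and signs work on a neighbourhood of $x$. The set $K\setminus K_1$ is compact.
\end{proof}

Fix $r\ge1$ with $|b|\le r$ for all $b$ in the set $\mathcal B$ corresponding to $F=\Sigma$.

\begin{lemma}\label{lem:moves}
Let $X$ be a filtered $G$-group.
\begin{enumerate}[(i)]
\item Every $x\in K\setminus K_1$ acts non-trivially on $X_{j-r}/X_{j+r}$ for all $j\ge r$.
\item For $1\ne x\in K$ there is $c>0$ such that, for all $n$, the fixed subgroup of $x$ in $X_0/X_n$ has index at least $c\,2^{n/2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise $x$ stabilises $b^{-1}X_j$ for all $b\in\mathcal B$. Then $\Sigma$ stabilises $X_j$ by Lemma~\ref{lem:uniform}, and $X_{j+1}=X_j$.

(ii) If $x\notin K_1$, then the fixed subgroup fails to cover $X_{j-r}/X_{j+r}$ for $j=r,3r,5r,\dots$, as long as $j+r\le n$. In general write $x=hx'h^{-1}$ with $x'\in K\setminus K_1$. Then $h^{-1}$ sends the elements of $X_{|h|}$ fixed by $x$ modulo $X_n$ to elements of $X_0$ fixed by $x'$ modulo $X_{n-|h|}$, and it multiplies Haar measure by a constant.
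\end{proof}

\begin{lemma}\label{lem:meet}
Any two non-trivial closed locally normal subgroups of $G$ meet non-trivially, and each has trivial centraliser.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_m\le K$ be pairwise commuting, non-trivial, compact subgroups normalised by $K_t$. Choose a commutator $x_i\ne1$ of two elements of $L_i$. Let $z_i$ be the index of the centre in the image of $L_i$ in $K/K_n$. Then $z_1\cdots z_m\le|K:K_n|$. A commutator depends only on its entries modulo the centre, so $x_i$ has at most $z_i^2$ conjugates under $K_t$ modulo $K_n$. Lemma~\ref{lem:moves}(ii) gives $\ell(n)\ge (m\log2/4r)n-O(1)$. Hence $m$ is bounded, and the first claim follows from Theorem~\ref{thm:CRW}(ii).

A non-trivial centraliser of $L$ would be closed and locally normal. It would meet $L$ in a non-trivial abelian locally normal subgroup, which is impossible.
\end{proof}

\begin{lemma}\label{lem:covers}
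Let $C\ne1$ be a compact locally normal subgroup of $G$ and let $g\in G$. Then $gK_ng^{-1}\subseteq CK_n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
For compact $L$ put $\delta(L)=\liminf\frac1n\log|L:L\cap K_n|$. This is finite and invariant under conjugation. Let $\delta_0$ be its infimum over non-trivial compact locally normal subgroups. Take $\mathcal B$ and $m$ from Lemma~\ref{lem:uniform} for $F=\{g\}$, and put $R=2m\max_{b\in\mathcal B}|b|+1$.

Let $\eta>0$ and choose such a subgroup $L$ with $\delta(L)<\delta_0+\eta$. After conjugating, $L$ contains some $x\in K\setminus K_1$. Put $L_b=bLb^{-1}$ and $E=C\cap\bigcap_{b\in\mathcal B}L_b$. Then $E\ne1$ by Lemma~\ref{lem:meet}, so $\delta(E)\ge\delta_0$.

Call $j$ \emph{bad} if, for some $b$, the groups $E\cap K_j$ and $L_b\cap K_j$ have different images in $K_j/K_{j+1}$. For infinitely many $n$ we have $\log|L_b:L_b\cap K_n|\le(\delta_0+\eta)n$ for all $b$ at once. For these $n$ there are at most $2\eta|\mathcal B|n/\log2+O(1)$ bad indices below $n$. If $\eta$ is small, there are therefore arbitrarily large $n$ with no bad index in $[n-R,n)$, and then
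\[L_b\cap K_{n-R}\subseteq CK_n\qquad(b\in\mathcal B).\]

Take such an $n$ so large that $K_{n-R}$ normalises $C$ and every $L_b$. Write $g=x_1\cdots x_{m'}k$. For $u\in K_n$ put $u_{m'}=kuk^{-1}\in K_n$ and $u_{i-1}=x_iu_ix_i^{-1}$. All $u_i$ lie in $K_{n-R}$, and $u_{i-1}u_i^{-1}\in L_{b_i}\cap K_{n-R}$. Hence $gug^{-1}=u_0\in CK_n$.
\end{proof}

\begin{corollary}\label{cor:contains}
If $g$ also commensurates $C$, then there is $t$ such that $C$ contains every $x\in\con(g)$ whose forward orbit lies in $K_t$.
\end{corollary}

\begin{proof}
Choose $t$ with $g^{-1}(C\cap K_t)g\le C$, and let $n\ge t$ satisfy $g^{-1}K_ng\subseteq CK_n$. Put $x_i=g^ixg^{-i}$. If $x_{i+1}\in CK_n$, then $x_{i+1}\in(C\cap K_t)K_n$, and so $x_i\in CK_n$. As $x_i\in K_n$ for large $i$, it follows that $x\in CK_n$. Now let $n\to\infty$.
\end{proof}

\subsection{A substitute for the Lie algebra}

\begin{proposition}\label{prop:module}
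There are a prime $p$ and an abelian filtered $G$-group $W=\bigcup_{j\in\ZZ}W_j$, with each $W_j$ pro-$p$ and with \eqref{eq:filtered} holding for all $j\in\ZZ$, such that:
\begin{enumerate}[(i)]
\item $\log|W_0:W_n|=O(n)$;
\item for $a\in A$, $W$ is the direct sum of the closed subgroups $\con_W(a)$, $\lev_W(a)$ and $\con_W(a^{-1})$.
\end{enumerate}
Moreover, the largest closed normal pro-$p$ subgroup $O_p(K)$ of $K$ is non-trivial.
\end{proposition}

\begin{proof}
\emph{The limit group.} Put $w(N)=\log|K_N:K_{N+1}|$. Choose $n_i\to\infty$ with $\ell(n_i)/n_i$ bounded. Let $\mu$ be a weak$^*$ cluster point, on the space $\beta\ZZ$ of ultrafilters, of the uniform probability measures on $\{0,\dots,n_i-1\}$. Then $\mu$ is translation invariant. Functions of $N$ with values in $[0,\infty]$ extend continuously to $\beta\ZZ$, and $\int w\,d\mu<\infty$.

For almost every $\omega$, all $w(\omega+j)$ are finite. The ultraproduct along $\omega$ of the groups $K_{N+j}/K_{N+j'}$ is then finite for all $j\le j'$. The inverse limit over $j'$ is a profinite group $T_j$, and $T=\bigcup_jT_j$ is a locally compact group in which every $T_j$ is open and normal. Conjugation induces an action of $G$ on $T$ satisfying \eqref{eq:filtered}. Replacing $\omega$ by $\omega+1$ shifts the indices by one.

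\emph{Splitting.} Let $a\in A$. For a compact open normal subgroup $P$ of $T$ put $P_n=\bigcap_{i=0}^na^iP$ and $P^n=\prod_{i=0}^na^iP$. The indices
\[
|P_n:P_{n+1}|=|P_n:P_n\cap aP_n|,\qquad |P^{n+1}:P^n|=|aP^n:aP^n\cap P^n|
\]
are non-increasing in $n$. Their limits $h(P)$ and $h^*(P)$ are at least $s_T(a^{-1})$ and $s_T(a)$ respectively. Equality holds exactly when $P_n$, respectively $P^n$, is tidy for large $n$. These limits are the exponential growth rates of $|P:P_n|$ and $|P^n:P|$. Hence $h$ weakly increases, and $h^*$ weakly decreases, when $P$ is made smaller.

The numbers $h(T_0)$ and $h^*(T_0)$ are measurable functions of $\omega$ that are monotone under a measure-preserving map. So, for almost every $\omega$ and all $a\in A$, the numbers $h(T_j)$ and $h^*(T_j)$ do not depend on $j$.

Some $T_j$ contains a tidy subgroup, whence $h(T_j)=s_T(a^{-1})$ for all $j$. Thus every $T_j$ contains a normal tidy subgroup. Some $T_j$ lies in one of these, whence $h^*(T_j)=s_T(a)$ for all $j$. Thus every $T_j$ also lies in a tidy subgroup. By Proposition~\ref{prop:tidy}, $\nub_T(a)=1$ and $T=\con(a^{-1})\lev(a)\con(a)$. The three factors are closed, and they are normal because the $T_j$ are. So the product is direct.

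\emph{The centre.} Put $K^{[0]}=K$, and let $K^{[i+1]}$ be the intersection of the maximal open normal subgroups of $K^{[i]}$. Then $K^{[i]}$ maps trivially to every continuous quotient of $K$ of order at most $2^i$. No $K^{[i]}$ is trivial. Otherwise the last non-trivial term would be a Cartesian product of finite simple groups, and $K$ would have a non-trivial abelian or finite normal subgroup.

Put $w_i(N)=\log|K^{[i]}\cap K_N:K^{[i]}\cap K_{N+1}|$. Some conjugate $L$ of $K^{[i]}$ meets $K\setminus K_1$. By Lemma~\ref{lem:moves}(i), $L$ contains a commutator in $K_{j-r}\setminus K_{j+r}$ for every large $j$. Conjugating back, we obtain
\[
w_i(N)+\dots+w_i(N+n-1)\ge n\log2/2r-c_i
\]
for all $n$ and all large $N$, with $c_i$ a constant. Integration gives $\int w_i\,d\mu\ge\log2/2r$. Since $w\ge w_0\ge w_1\ge\cdots$, the function $\inf_iw_i$ has positive integral.

By Poincar\'e recurrence we may fix $\omega$ such that $\inf_iw_i(\omega+j)>0$ for infinitely many $j>0$, and such that all the above holds. We also require Birkhoff's theorem to hold at $\omega$ for the functions $w1_{\{w>t\}}$, $t=0,1,2,\dots$, with averages that tend to $0$ as $t\to\infty$.

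For each of these $j$, compactness gives an element of $T_j\setminus T_{j+1}$ that lies, for every $i$, in the closure of the subgroup of $T$ represented by $K^{[i]}$. It acts trivially on each finite group $T_{-n}/T_n$, so it is central. Hence $Z(T)$ is not discrete.

Only primes at most $|\Sigma|$ divide the orders $|K_N:K_{N+1}|$. So the $p$-primary component $W$ of $Z(T)$ is not discrete for some $p$. Put $W_j=W\cap T_j$. If $W_j=W_{j+1}$, then \eqref{eq:filtered} would give $W_j=0$. Thus $W$ is a filtered $G$-group. It inherits (ii) from $T$, and (i) is Birkhoff's theorem.

\emph{The subgroup $O_p(K)$.} Choose $t$ such that the Birkhoff average of $w1_{\{w>t\}}$ is less than $\log2/2r$. For large $i$, $K^{[i]}$ acts trivially on $W_j/W_{j+1}$ whenever $w(\omega+j)\le t$. Suppose that $x\in K^{[i]}$ generates a non-trivial pro-$q$ group with $q\ne p$. It acts on $W_0/W_n$ with order a power of $q$. So the index of its fixed subgroup is the product of the corresponding indices in the groups $W_j/W_{j+1}$. This contradicts Lemma~\ref{lem:moves}(ii) for large $n$. Hence $K^{[i]}$ is pro-$p$.
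\end{proof}

To make the action continuous, we pass to a compact extension of $G$. Identify $G$ with its graph in $G\times\Aut(W)$. The automorphisms of $W$ preserving every $W_j$ form a profinite group, so the closure $\widehat K_n$ of $K_n$ is compact. We have $h\widehat K_{n+|h|}h^{-1}\le\widehat K_n$ for $h\in G$. Therefore $D=\bigcap_n\widehat K_n$ is normalised by $G$, and
\[H=DG\]
is a locally compact group with open subgroup $\widehat K_0$ and with $H/D=G$. It acts continuously on $W$. The action is faithful: $D$ acts faithfully, and a normal subgroup $N\not\le D$ satisfies $N\widehat K_0=H$, whereas $W_0$ is not $H$-invariant.

Call a compact locally normal subgroup of $H$ \emph{essential} if it is not contained in $D$. The intersection of two essential subgroups is essential. Indeed, it contains the commutator of suitable open subgroups of them, and their images in $G$ do not commute by Lemma~\ref{lem:meet}.

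\begin{lemma}\label{lem:nofixed}
An essential subgroup cannot fix pointwise a non-zero $a$-invariant subgroup of $\con_W(a)$, where $a\in A$.
\end{lemma}

\begin{proof}
Write $W^L$ for the fixed subgroup of $L$, and put
\[\delta(L)=\limsup\tfrac1n\log|W^L\cap W_0:W^L\cap W_n|.\]
This is bounded and invariant under conjugation. Let $\delta_1$ be its supremum over essential subgroups. Take $\mathcal B$ and $m$ from Lemma~\ref{lem:uniform} for $F=\Sigma$, and put $R=2mr$.

Suppose that $C$ is essential and fixes all $a^nv$, where $0\ne v\in\con_W(a)$. Choose an essential $L$ with $\delta(L)>\delta_1-\eta$. After conjugating, $L$ contains some $x$ with image in $K\setminus K_1$. Put $L_b=bLb^{-1}$ and $E=C\cap\bigcap_bL_b$. Then $E$ is essential, and $W^E$ contains $W^C$ and every $W^{L_b}$.

Count bad indices as in Lemma~\ref{lem:covers}. For small $\eta$ there are intervals of length $R+|a|$, arbitrarily far out, on which $W^E$ and all $W^{L_b}$ have the same image in each $W_j/W_{j+1}$. The levels of the vectors $a^nv$ tend to infinity in steps of at most $|a|$. So there are $j$ and $u\in W^E\cap(W_j\setminus W_{j+1})$ with $u\in W^{L_b}+W_{j+R}$ for every $b$.

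Hence $bx^{\pm1}b^{-1}u-u\in W_{j+R-2r}$. Each $s\in\Sigma$ is a product of at most $m$ such conjugates followed by an element of $\widehat K_0$, so $s^{-1}u\in W_j$. Then $u\in W_{j+1}$ by \eqref{eq:filtered}, a contradiction.
\end{proof}

\section{Root groups and highest weights}\label{sec:highest}

From now on $\con$, $\lev$ and $\nub$ refer to $H$ unless they carry a subscript. By Propositions~\ref{prop:roots} and~\ref{prop:module}, $W=W^0\oplus\bigoplus_\alpha W^\alpha$, where $W^0=\bigcap_a\lev_W(a)$. For $a\in A$, the group $\pr(a)$ preserves the series
\begin{equation}\label{eq:flag}
0\le\con_W(a)\le\pr_W(a)\le W,
\end{equation}
and $\overline{\con(a)}$ acts trivially on its middle factor. The group $\lev(a)$ preserves all three summands in Proposition~\ref{prop:module}(ii).

For $1\ne b\in A$, let $H_b$ be the closed subgroup generated by $\con(b)$ and $\con(b^{-1})$. By Proposition~\ref{prop:tidy}, it is normalised by any subgroup $U$ tidy for $b$, and $H_b\cap U$ is essential. Hence
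\begin{equation}\label{eq:star}
\text{$H_b$ does not fix pointwise any non-zero $A$-invariant subgroup of any $W^\alpha$.}
\end{equation}

\subsection{Root groups}

\begin{lemma}\label{lem:nub}
$\nub(a)=1$ for every $a\in A$.
\end{lemma}

\begin{proof}
Suppose that $Q=\nub(a)\ne1$. Any compact $A$-invariant subgroup lies in every $\lev(c)$, so it preserves $W^0$ and every $W^\alpha$.

To \emph{reduce $Q$ at $c\in A$} means to replace $Q$ by $\nub_Q(c)$ if that is non-trivial. Otherwise we leave $Q$ unchanged and say that reduction \emph{fails}. In that case $Q$ has arbitrarily small open $c$-invariant subgroups. In any sequence of reductions $Q$ remains $A$-invariant, and it contains a non-trivial element contracted by some element of $A$. So reduction cannot fail at two independent elements. After a successful reduction at $c$ we have $Q\le\nub(c)$, so that $Q$ acts trivially on $\lev_W(c)$.

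Reduce at a list of at least two pairwise independent elements, including a generator of the kernel of each weight of $W$. Since $H$ is faithful, reduction fails at exactly one of them, say $b$. Now $Q$ acts trivially on $W^0$ and on $\con_W(b^{\pm1})$.

Apply \eqref{eq:willis} to the action of $A$ on $\overline{\con(b)}$. Each factor $U_j$ lies in $\lev(c_j)$ for some $c_j\ne1$. We may take $c_j$ independent of $b$, since otherwise $U_j\le\nub(b)$, which lies in every $\lev(c)$. Do the same for $b^{-1}$, and reduce $Q$ at all these $c_j$. None of these reductions fails.

Let $q\in Q$ and $y\in U_j$. The commutator $[q,y]$ lies in $\nub(c_j)$, so it preserves the three summands of $W$ associated with $b$. On each factor of the series \eqref{eq:flag} for $b$ (or $b^{-1}$), one of $q$ and $y$ acts trivially. Hence $[q,y]=1$. The $A$-conjugates of the $U_j$ generate a group containing $\con(b^{\pm1})$, so $Q$ centralises $H_b$.

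For $y\in\con(b^{\pm1})$ and $v\in\lev_W(b)$ we now have
\[(y-1)(q-1)v=(q-1)(y-1)v=0,\]
because $(y-1)v\in\con_W(b^{\pm1})$. Since $Q\ne1$, there is $\theta$ with $\theta(b)=0$ and $[Q,W^\theta]\ne0$. This subgroup is fixed by $H_b$, contrary to \eqref{eq:star}.
\end{proof}

Proposition~\ref{prop:roots} now applies to $H$. The letter $U$ will always denote a subgroup of $H$ tidy for $A$, with $U_\alpha$ and $M$ as in that proposition. Regular elements are to be regular for both $H$ and $W$.

\begin{lemma}\label{lem:nilp}
\begin{enumerate}[(i)]
\item For $a\in A$, $\con(a)$ is locally pro-$p$ and acts nilpotently on $W$.
\item If $C$ is essential and commensurated by $A$, then $C$ contains all $U_\alpha$ when $U$ is small enough.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $D\le\lev(a)$, the group $\con(a)$ injects into $G$. The subgroup $O_p(K)$ is commensurated by $G$. By Corollary~\ref{cor:contains} it contains the image of $U\cap\con(a)$ for small $U$. Now $a$ contracts both $\con_W(a)$ and the Pontryagin dual of $W/\pr_W(a)$. The semidirect products of these groups with $\con(a)$ are nilpotent by Proposition~\ref{prop:GW}(ii). So $\con(a)$ acts nilpotently on each factor of \eqref{eq:flag}.

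(ii) Let $\alpha(a)>0$. For small $U$ we have $U_\alpha\le CD$ by Corollary~\ref{cor:contains}, and also $a^{-1}(C\cap U)a\le C$. By Lemma~\ref{lem:nub}, $D\cap U$ has arbitrarily small open $a$-invariant subgroups $D'$. Let $x\in U_\alpha$. Since $CD'$ is a neighbourhood of $1$ in $CD$, it contains $a^ixa^{-i}$ for large $i$. Descending induction on $i$, as in Corollary~\ref{cor:contains}, gives $x\in CD'$. Hence $x\in C$.
\end{proof}

For $y\in U_\alpha$ and $z\in U_{-\alpha}$, write uniquely
\begin{equation}\label{eq:myz}
yz=z'\,m(y,z)\,y'\qquad(z'\in U_{-\alpha},\ m(y,z)\in M,\ y'\in U_\alpha).
\end{equation}
Let $M^\dagger=M^\dagger(U)$ be the closed subgroup generated by the $A$-conjugates of all these elements $m(y,z)$. It is normal in $MA$. For regular $g$ put $U^\pm=U\cap\con(g^{\pm1})$.

\begin{lemma}\label{lem:dagger}
The set $U^\dagger=U^-M^\dagger U^+$ does not depend on $g$. It is a closed normal subgroup of $U$ that is commensurated by $A$, and $U=U^\dagger M$.
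\end{lemma}

\begin{proof}
By \eqref{eq:myz}, the compact set $U_{-\alpha}M^\dagger U_\alpha$ is closed under multiplication. It is therefore a group, and so equals $U_\alpha M^\dagger U_{-\alpha}$. If $b$ lies on the wall $\ker\alpha$ of the chamber containing $g$, and $\alpha(g)>0$, then
\[U^-M^\dagger U^+=(U\cap\con(b^{-1}))\,U_{-\alpha}M^\dagger U_\alpha\,(U\cap\con(b)).\]
So the set is unchanged on crossing a wall. It is consequently stable under right multiplication by $M^\dagger$ and by every $U_\alpha$, and hence is the group that these generate. The remaining claims follow from $U=U^-MU^+$ and the $A$-invariance of $M^\dagger$.
\end{proof}

\subsection{Highest weight subgroups}

A closed subgroup of $\con(a)$ or $\con_W(a)$ is \emph{admissible} if it is invariant under $A$, and under $M$ for small $U$. A \emph{section} is a quotient of admissible subgroups. It is \emph{irreducible} if it is non-trivial and has no proper non-trivial admissible subgroup. Minimal admissible subgroups exist by Proposition~\ref{prop:GW}(i), and an irreducible abelian section has a single weight.

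\begin{definition}
For regular $g$, a \emph{$g$-vertex} is an irreducible subgroup $V\le\con_W(g)$ fixed pointwise by $\con(g)$. It is \emph{inert} if $M^\dagger(U)$ acts trivially on $V$ for some $U$.
\end{definition}

For a $g$-vertex put $Y(V)=[\con(g^{-1}),V]$. This is invariant under $A$, and under $M$ for small $U$. If it contained $V$, iteration would give $V=0$ by Lemma~\ref{lem:nilp}(i). Hence $V\cap Y(V)=0$.

\begin{proposition}\label{prop:vertex}
There is a vertex that is not inert.
\end{proposition}

\begin{proof}
Some $W^\alpha$ is non-zero, since otherwise every $\con(a)$ would act trivially on $W$. By nilpotence there is a vertex $V_0$.

Suppose that $V_i$ is a $g_i$-vertex of weight $\theta$. By \eqref{eq:star}, it is moved by some $H^\alpha$ with $\alpha\ne\pm\theta$. Choose a regular $g_{i+1}$ on which $\alpha$ and $\theta$ are positive. Then $[\con(g_{i+1}),V_i]$ is non-zero, and by nilpotence it contains a $g_{i+1}$-vertex $V_{i+1}$.

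For every $U$ and every open subgroup $\Lambda\le V_i$, the group $[U^\dagger,\Lambda]$ contains an open subgroup of $V_{i+1}$. To see this, we may assume that $\Lambda$ is compact and $g_{i+1}\Lambda\le\Lambda$. Then Proposition~\ref{prop:GW}(i) shows that $[U\cap\con(g_{i+1}),\Lambda]$ is open in $[\con(g_{i+1}),V_i]$. By induction, $[U^\dagger,V_i]$ contains an open subgroup of $V_j$ for every $j>i$.

If $V_i$ is inert, then Lemma~\ref{lem:dagger} gives $[U^\dagger,V_i]\le Y(V_i)$ for small $U$. Since $Y(V_i)$ is $A$-invariant, it then contains $V_j$ for all $j>i$. One group $N$ occurs as $\con(g_i^{-1})$ for infinitely many $i$. If every $V_i$ were inert, we would have non-zero subgroups $V_{i_1},V_{i_2},\dots$ with $V_{i_{n+1}}\le[N,V_{i_n}]$. This contradicts Lemma~\ref{lem:nilp}(i).
\end{proof}

Fix a $g$-vertex $V$ that is not inert, and take $U$ so small that $M$ preserves $V$. For $u=u^-mu^+\in U^-MU^+$ put $\varphi(u)=m|_V$. For $u\in U$ and $v\in V$ define
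\[f_{u,v}\colon U\to V,\qquad f_{u,v}(x)=\varphi(xu)v.\]

\begin{lemma}\label{lem:count}
For every sufficiently small compact open $\Lambda\le V$ there is $c$ with the following property. For $n\ge1$, the additive group generated by the $f_{u,v}$ with $u\in U$ and $v\in\Lambda$ has at most $e^{cn}$ classes modulo functions with values in $g^n\Lambda$.
\end{lemma}

\begin{proof}
Put $Y=Y(V)$, and let $\pi\colon W\to\con_W(g)/\con_Y(g)$ be the projection given by Proposition~\ref{prop:module}(ii). It commutes with $g$, and it embeds $V$ as a closed subgroup. By Proposition~\ref{prop:tidy}(i) applied to $Y$, it vanishes on an open subgroup of $Y$. Since $uv-\varphi(u)v\in Y$, we have $\pi(uv)=\varphi(u)v$ for all $u\in U$ and all small $v\in V$.

Let $X$ be the group generated by $U\Lambda$. It lies in some $W_i$. The map sending $\xi\in X$ to the function $x\mapsto\pi(x\xi)$ is a homomorphism onto the group in the statement.

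Choose $j$ with $\pi(W_j)\cap V\le\Lambda$, and $e$ with $UW_l\subseteq W_{l-e}$ for all $l$. If $\xi\in X\cap W_{j+e+n|g|}$, then $\pi(x\xi)\in g^n\pi(W_j)\cap V\le g^n\Lambda$ for all $x\in U$. The claim follows from Proposition~\ref{prop:module}(i).
\end{proof}

\section{Construction of the field}\label{sec:field}

\subsection{Equivariant biadditive maps}

In this section a \emph{module} is a locally compact abelian group $X$ of exponent $p$, with an action of $A$, that is contracted by some $c\in A$. It is then a finite-dimensional vector space over $\FF_p((c))$.

Put $F=\FF_p((t))$, and let $X^*$ be the $F$-space of continuous additive maps $X\to F$. Call $\psi\in X^*$ \emph{finite} if its $A$-orbit spans a finite-dimensional space. For $0\ne f\in F[T]$, the kernel of $f(c)$ on $X^*$ is $A$-invariant. It is finite-dimensional, because its elements are determined by finitely many values through a linear recurrence. So $\psi$ is finite exactly when it is killed by some $f(c)$.

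It follows that non-zero finite functionals exist if $X\ne0$. It also follows that a finite functional on a closed submodule extends to a finite functional on $X$, by means of an $\FF_p((c))$-linear projection.

Let $X_1$ and $X_2$ be modules, each with a single weight, and suppose that the two weights are linearly independent. Choose $a,b\in A$ and compact open subgroups $\Lambda_i\le X_i$ such that
\[
\text{$a$ contracts $X_1$},\quad a\Lambda_1\le\Lambda_1=b\Lambda_1,\qquad
\text{$b$ contracts $X_2$},\quad b\Lambda_2\le\Lambda_2=a\Lambda_2.
\]
For a function on $X_1\times X_2$, let $a_1$ denote precomposition with $a$ in the first variable only, and $b_2$ precomposition with $b$ in the second variable only. The \emph{rank} of a biadditive map $\Psi\colon X_1\times X_2\to F$ is the dimension of the span of the functionals $\Psi(x,\cdot)$.

\begin{lemma}\label{lem:rigid}
Let $Z$ be a module, or a finite-dimensional representation of $A$ over $F$. A continuous equivariant biadditive map $B\colon X_1\times X_2\to Z$ is determined by its values on a fixed finite set.

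Consequently, suppose that the diagonal $A$-orbit of a continuous biadditive $\Psi\colon X_1\times X_2\to F$ spans a finite-dimensional space. Then $\Psi$ is a finite sum of products of finite functionals.
\end{lemma}

\begin{proof}
Let $R_1$ and $R_2$ be transversals for $\Lambda_1/a\Lambda_1$ and $\Lambda_2/b\Lambda_2$, and suppose that $B$ vanishes on $R_1\times R_2$. For $x=r_1+ax'\in\Lambda_1$ and $y=r_2+by'\in\Lambda_2$ we have
\[B(x,y)=aB(x',a^{-1}y)+bB(b^{-1}r_1,y').\]
So the group $P$ generated by $B(\Lambda_1,\Lambda_2)$ satisfies $P\le\sum_{i+j=n}a^ib^jP$ for every $n$. The right side is generated by the sets $B(a^i\Lambda_1,b^j\Lambda_2)$, which tend to $0$ uniformly as $n\to\infty$. Hence $P=0$. Since $ab$ contracts both $X_1$ and $X_2$, it follows that $B=0$.

For the second claim, let $Z$ be the dual of the span of the orbit of $\Psi$. Evaluation is an equivariant map into $Z$. The space of such maps is finite-dimensional, and $a_1$ and $b_2$ act on it. So $\Psi$ is killed by a non-zero polynomial in $a_1$ and by one in $b_2$.
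\end{proof}

The next lemma is a quantitative converse. It detects finite functionals without reference to $A$.

\begin{lemma}\label{lem:degree}
Let $X$ be a module contracted by $c$. Let $B\colon X_1\times X_2\to X$ be continuous, equivariant and biadditive, with image generating a dense subgroup. There is a constant $\kappa$ such that, for all $\psi\in X^*$,
\[\deg\psi:=\dim\operatorname{span}\{\psi c^i\mid i\in\ZZ\}\le\kappa\cdot\operatorname{rank}(\psi\circ B).\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rigid}, the continuous equivariant biadditive maps $X_1\times X_2\to X$ form a finite-dimensional space over $\FF_p((c))$. The operators $a_1$ and $b_2$ contract this space. So it also has finite dimensions $n_1$ over $\FF_p((a_1))$ and $n_2$ over $\FF_p((b_2))$. The three operators $c,a_1,b_2$ commute. Hence, for every $i\in\ZZ$,
\begin{equation}\label{eq:relations}
a_1^iB\in\sum_{j<n_2}\FF_p((b_2))\,a_1^jB,\qquad c^iB\in\sum_{j<n_1}\FF_p((a_1))\,c^jB.
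\end{equation}

Let $\Psi=\psi\circ B$ have finite rank $\rho$, and let $e_1,\dots,e_d$ be a basis of $X_1$ over $\FF_p((a))$. The requirement
\[(f(a_1)\Psi)(a^je_l,\cdot)=0\qquad(0\le j<n_2,\ 1\le l\le d)\]
imposes at most $dn_2\rho$ linear conditions on $f\in F[T]$. So it is met by some $f\ne0$ of degree at most $dn_2\rho$. By the first relation in \eqref{eq:relations} it then holds for all $j\in\ZZ$. By continuity, $f(a_1)\Psi=0$.

Thus $f(a_1)$ also kills each $\psi c^jB=\Psi\circ(c^j\times c^j)$. The images of $\psi c^jB$ under integer powers of $a_1$ therefore span a space of dimension at most $\deg f$. This space is closed under pointwise limits, so it contains the images under Laurent series in $a_1$. By the second relation in \eqref{eq:relations}, the maps $\psi c^iB$ span a space of dimension at most $n_1\deg f$. Composition with $B$ is injective on $X^*$, so $\kappa=dn_1n_2$ will do.
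\end{proof}

\begin{lemma}\label{lem:finitespan}
Let $H^\beta$ act continuously on a module $X$, compatibly with $A$, and suppose that $X$ is contracted by some $b\in\ker\beta$. If $E\le X^*$ is finite-dimensional and $A$-invariant, then so is the span of $EH^\beta$.
\end{lemma}

\begin{proof}
Put $N=H^\beta$. Some element of $A$ contracts $X\rtimes N$, so $N$ acts nilpotently. We use induction on the length of the series $X>[N,X]>\cdots>X'>0$. The case of a trivial action is clear.

For $\psi\in E$ and $y\in N$ put $\theta_\psi(y)=\psi\circ(y-1)$, a functional vanishing on $X'$. By induction, the restrictions of these functionals to $[N,X]$ span a finite-dimensional $A$-invariant space. Extend a basis of it to finite functionals on $X/X'$. By induction again, these lie in a finite-dimensional space $E'$ invariant under $A$ and $N$.

Each $\theta_\psi(y)$ agrees on $[N,X]$ with an element of $E'$, so
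\[\theta_\psi(yy')-\theta_\psi(y)-\theta_\psi(y')=\theta_\psi(y)\circ(y'-1)\in E'.\]
Choose $f\ne0$ such that $f(b)$ kills $E'$. Then $\Psi_\psi(y,x)=(\theta_\psi(y)f(b))(x)$ is biadditive. It factors through the largest Hausdorff elementary abelian quotient of $N$, which is a module of weight $\beta$. The maps $\Psi_\psi$ form a finite-dimensional space invariant under the diagonal action.

No weight of $X$ is $\pm\beta$, so Lemma~\ref{lem:rigid} applies on each weight subgroup of $X$. It shows that the functionals $\theta_\psi(y)f(b)$ span a finite-dimensional space. Since $f(b)$ has finite-dimensional kernel, so do the $\theta_\psi(y)$. Invariance under $A$ is clear.
\end{proof}

\subsection{Scalars on a vertex}

\begin{proposition}\label{prop:field}
For $U$ small enough, $V$ is a finite-dimensional topological vector space over a local field $k$ whose action commutes with $M^\dagger$ and with a positive power of $g$.
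\end{proposition}

\begin{proof}
By Proposition~\ref{prop:GW}(ii) and irreducibility, $V$ is a $\QQ_p$-space or has exponent $p$. In the first case take $k=\QQ_p$. In the second, let $\theta$ be the weight of $V$. We work with the Pontryagin dual $X=V^\vee$, which is an irreducible module contracted by $c=g^{-1}$.

\emph{Step 1: a biadditive map.} By \eqref{eq:star}, some $N=H^\alpha$ with $\alpha\ne\pm\theta$ moves $V$. Put $P=[N,V]$. By nilpotence $P/[N,P]\ne0$; let $V'$ be an irreducible quotient of it. The map $N\times V\to V'$ induced by $(y,v)\mapsto yv-v$ is non-zero, continuous, equivariant and biadditive.

An element of $\ker\theta$ contracting $N$ contracts the values of this map, and so does an element of $\ker\alpha$ contracting $V$. Hence the weight $\gamma$ of $V'$ is independent of $\theta$ and of $\alpha$. Let $X_1$ be an irreducible subgroup of the quotient of $N$ by the left kernel of the map, and put $X_2=(V')^\vee$. Dualising gives a non-zero map
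\[B\colon X_1\times X_2\to X.\]
It is equivariant under $A$ and under $M_0=M(U_0)$, for some fixed small $U_0$. Its image generates a dense subgroup, by irreducibility. The weights $\alpha,-\gamma,-\theta$ of $X_1,X_2,X$ are pairwise independent.

\emph{Step 2: the elements $m(y,z)$.} We claim that, if $E\le X^*$ is finite-dimensional and $A$-invariant, then there is another such space $E'$ containing $Em(y,z)$ for all the elements \eqref{eq:myz} defined by $U_0$.

Fix $\beta$, and consider $y\in H^\beta$ and $z\in H^{-\beta}$. Let $Z$ be one of $X_1,X_2,X$ whose weight is not $\pm\beta$. Then $Z$ is a section of a module on which $\lev(b)$ acts and which is contracted by $b$, for a suitable generator $b$ of $\ker\beta$. For $X$ and $X_2$ use the dual of the $p$-torsion subgroup of $\con_W(b^{-1})$. For $X_1$ use a closed characteristic series of the nilpotent group $\con(b)$ whose factors have exponent $p$ or are $\QQ_p$-spaces; being irreducible, $X_1$ is a section of a factor of the first kind.

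By \eqref{eq:myz}, $m(y,z)$ is a product of four elements of $H^{\pm\beta}$. Extending finite functionals and applying Lemma~\ref{lem:finitespan} four times proves the analogue of the claim for $Z$ and $\beta$.

This covers $X$ unless $\beta=\pm\theta$, in which case it covers $X_1$ and $X_2$. By Lemma~\ref{lem:rigid}, $E\circ B$ lies in $E_1\otimes E_2$ for some finite-dimensional $A$-invariant $E_i\le X_i^*$. For $m=m(y,z)$ and $\psi\in E$, the map $\psi m\circ B=\psi\circ B\circ(m\times m)$ then lies in a fixed finite-dimensional $A$-invariant space. As composition with $B$ is injective, the claim follows.

\emph{Step 3: an invariant space of functionals.} Let $\psi_0\ne0$ be a finite functional on $X$, and put $\Omega=\psi_0M_0$. The rank of $\psi\circ B$ is finite and constant on $\Omega$. By Lemma~\ref{lem:degree}, $\deg$ is bounded on $\Omega$. The set $\Omega_1$ on which it is maximal is open in $\Omega$, for the topology of pointwise convergence.

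Let $\psi\in\Omega_1$ have minimal polynomial $f$ under $c$. Put $E=\ker f(c)$, and take $E'$ as in Step~2. Only finitely many polynomials occur as minimal polynomials of elements of $E'$. Those that are different from $f$ and have degree at most $\deg f$ do not kill $\psi$, nor any functional close to $\psi$. So all elements of $\Omega\cap E'$ close to $\psi$ lie in $E$.

For small $U$, it follows that $\psi M\cap E$ is stable under all the elements $m(y,z)$ defined by $U$. It is therefore stable under the compact group $M^\ddagger(U)$ that they generate.

Let $E_\psi$ consist of the elements of $E$ whose $M^\ddagger(U)$-orbit lies in $E$ for some $U$. This is an $A$-invariant subspace containing $\psi$. As it is finite-dimensional, one $U$ serves for all its elements. Then $E_\psi$ is invariant under $A$ and $M^\ddagger(U)$, and hence under $M^\dagger(U)$.

For small $U$ we have $\psi M\subseteq\Omega_1$. So the common kernel of all the spaces $E_{\psi'}$, $\psi'\in\Omega_1$, is killed by $\psi MA$, and is zero by irreducibility. By the chain condition, finitely many of these spaces already have trivial common kernel. Thus, for small $U$, there is a finite-dimensional $M^\dagger A$-invariant space $\mathcal E\le X^*$ that separates the points of $X$.

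\emph{Step 4: the centre.} Let $R\le\End(X)$ be the ring generated by $M^\dagger$. It is normalised by $MA$ and acts faithfully on $\mathcal E$, so it satisfies a polynomial identity and its prime radical is nilpotent. The common kernel in $X$ of the radical is then non-zero and $MA$-invariant, so it is all of $X$. Hence $R$ is semiprime.

If $R$ is finite, some $c^n$ centralises it, and we take $k=\FF_p((c^n))$. Suppose that $R$ is infinite. Choose an $M$-invariant compact open $\Lambda\le X$ with $c\Lambda\le\Lambda$. There is an open subgroup $M_1\le M$, normal in $MA$, that acts trivially on $\Lambda/c\Lambda$ and hence on every $c^i\Lambda/c^{i+1}\Lambda$. Let $J$ be the ideal of $R$ generated by the $m-1$ with $m\in M_1\cap M^\dagger$. It has finite index, is $MA$-invariant, and satisfies $Jc^i\Lambda\subseteq c^{i+1}\Lambda$.

By Rowen's theorem~\cite{Ro}, a non-zero ideal of a semiprime ring with a polynomial identity meets the centre non-trivially. The centre of $R$ is reduced. So $J$ meets non-trivially the subring $Z$ of $q$-th powers of central elements, for every power $q$ of $p$. For large $q$, $Z$ spans a commutative separable $F$-algebra of operators on $\mathcal E$. Such an algebra has finitely many automorphisms, so some $c^n$ with $n\geq 1$ centralises $Z$.

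Now $Z$ is a commutative ring of $\FF_p((c^n))$-linear operators on $X$. By irreducibility, its ideal $J\cap Z$ has trivial common kernel. So this ideal is not nilpotent on any of the finitely many generalised eigenspaces of $Z$. By prime avoidance it contains an operator $z$ that is invertible on $X$. Then $z$ contracts $X$ and commutes with $M^\dagger$ and $c^n$. Its transpose makes $V$ a locally compact, hence finite-dimensional, vector space over $k=\FF_p((z))$.
\end{proof}

\section{The characterisation of algebraic groups}\label{sec:main}

It remains to turn the scalars on $V$ into a representation, and then to pass from a locally normal subgroup to the whole group. The standing assumptions on $G$ remain in force for the first result.

\begin{proposition}\label{prop:linear}
There are a compact open subgroup $O\le H$ and closed normal subgroups $C\le U'$ of $O$ such that $C\le D$, $U'\not\le D$, and $U'/C$ is a compact linear group over a local field.
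\end{proposition}

\begin{proof}
Take $U$ and $k$ as in Proposition~\ref{prop:field}. Let $\mathfrak o$ be the valuation ring of $k$, with uniformiser $\varpi$. For an open subgroup $U'\le U^\dagger$, let $\mathcal L(U')$ be the $k$-span of the restrictions to $U'$ of the $f_{u,v}$ with $u\in U'$ and $v\in V$. The values of $\varphi$ on $U^\dagger$ commute with $k$, so $\lambda f_{u,v}=f_{u,\lambda v}$ on $U'$ for $\lambda\in k$. The group $U'$ acts on $\mathcal L(U')$ by right translation.

We show that $\mathcal L(U')$ is finite-dimensional. Let $\Lambda$ be a small $\mathfrak o$-lattice in $V$. Choose $n_0$ such that $g^{n_0}$ commutes with $k$ and $g^{n_0}\Lambda\le\varpi\Lambda$. Suppose that $d$ of the spanning functions are linearly independent. After scaling, their vectors $v$ lie in $\Lambda$. They remain independent on a finite subset of $U'$, so their $\mathfrak o$-span has at least $p^{dn-O(1)}$ classes modulo functions with values in $g^{n_0n}\Lambda\le\varpi^n\Lambda$. Lemma~\ref{lem:count} bounds $d$.

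Choose $U'$ normal in $U$ with $\dim\mathcal L(U')$ as small as possible. The representation of $U'$ is continuous, and its kernel is
\[C=C(U')=\{y\in U'\mid\varphi(xyu)=\varphi(xu)\text{ for all }x,u\in U'\}.\]
This is normal in $O=U'M$, which is open in $U$. The group $U'$ contains open subgroups of $U^\pm$, so $U'\not\le D$.

For an open subgroup $U''\le U'$, minimality shows that restriction is an isomorphism from $\mathcal L(U')$ onto $\mathcal L(U'')$. Hence $C(U'')=C\cap U''$. Since $A$ commensurates $U^\dagger$, and $\varphi(aua^{-1})=a\varphi(u)a^{-1}$ for $u$ near $1$, it follows that $A$ commensurates $C$.

Suppose that $C\not\le D$. By Lemma~\ref{lem:nilp}(ii), $C$ then contains the root subgroups of a small tidy subgroup, and hence its elements $m(y,z)$. These elements and their $A$-conjugates act trivially on $V$. So $V$ is inert, contrary to its choice.
\end{proof}

\begin{theorem}\label{thm:main}
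Let $G$ be a non-discrete, compactly generated, topologically simple, totally disconnected, locally compact group. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ has linear local growth and has a subgroup $A\cong\ZZ^2$ of flat-rank two.
\item $G$ is topologically isomorphic to $\mathbf G(k)/Z$, where $k$ is a non-archimedean local field, $\mathbf G$ is a simply connected, absolutely almost simple $k$-group of $k$-rank at least two, and $Z$ is the centre of $\mathbf G(k)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (ii). Conjugation by a fixed element changes the level of congruence subgroups by a bounded amount. So $K_n$ contains a congruence subgroup of level $O(n)$, and $\ell(n)=O(n)$. The flat-rank of $G$ is the $k$-rank of $\mathbf G$, and is attained in a split torus~\cite{BRW}. This gives (i).

Assume (i), and put $\Gamma=U'/C$ as in Proposition~\ref{prop:linear}. There is a non-trivial homomorphism $\Gamma\to G$, and closed $O$-invariant subgroups of $\Gamma$ have locally normal image. By Theorem~\ref{thm:CRW}(i), the soluble radical of $\Gamma$ maps trivially, and we factor it out.

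Take $\Gamma_2\le\Gamma_1$ as in Theorem~\ref{thm:Pink}(i). The closed derived subgroup of an $O$-invariant open subgroup of $\Gamma_1$ is $O$-invariant, and it is open in $\Gamma_2$ by Theorem~\ref{thm:Pink}(ii). So there is an $O$-invariant open subgroup $\Delta$ of $\Gamma_2$ that lies in a product $\Delta_1\times\dots\times\Delta_t$ of standard groups. Its image in $G$ is infinite, since otherwise repeated use of Theorem~\ref{thm:CRW}(i) would show that $\Gamma$ maps trivially.

The groups $\Delta\cap\Delta_i$ are the maximal hereditarily just infinite closed normal subgroups of $\Delta$, so $O$ permutes them. One of them has infinite image in $G$, and it therefore maps injectively. We obtain a standard, compact, locally normal subgroup $L\le G$. Identify $L$ with an open subgroup of an algebraic group $S$.

For $h\in G$, the group $L\cap hLh^{-1}$ is non-trivial by Lemma~\ref{lem:meet}, and it is locally normal. It is therefore infinite, and open in $L$. Thus $G$ commensurates $L$. By Theorem~\ref{thm:Pink}(ii), conjugation defines a homomorphism $\iota\colon G\to\Aut(S)$ that extends the inclusion of $L$ in $S$. It is injective, because open subgroups of $L$ have trivial centraliser in $G$.

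The group $\iota(G)\cap S$ is open in $S$. It is not compact, for otherwise its preimage would be a non-trivial compact normal subgroup of $G$. By Theorem~\ref{thm:Pink}(iii) it equals $S$. So $\iota^{-1}$ restricts to an injective homomorphism $S\to G$ with normal image, and this is continuous because it is continuous on $L$. Its image is closed by Theorem~\ref{thm:Pink}(iii), and hence is $G$. By the open mapping theorem, $G\cong S$. The $k$-rank is at least two by~\cite{BRW}.
\end{proof}

\begin{corollary}
Let $G\in\SS$ have an abelian subgroup of flat-rank at least two. Either $G$ is algebraic and $\ell(n)$ lies between two positive multiples of $n$, or $\ell(n)/n\to\infty$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main}, noting that $\ell(n)\ge n\log2$ because $K_n\ne K_{n+1}$.
\end{proof}

\section{Comments and Questions}\label{sec:questions}

\begin{remark}
The flat subgroup in Theorem~\ref{thm:main} is abelian, as it is in the construction of $P$-graphs in~\cite{PRW}. Under the growth hypothesis, the theorem identifies the ambient group of any such $P$-graph of flat-rank at least two, and provides a Bruhat--Tits building on which that group acts. We have not treated flat groups that contain no abelian subgroup of flat-rank two.
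\end{remark}

\begin{remark}
Higher rank is used in Lemma~\ref{lem:nub} and, essentially, in Lemma~\ref{lem:rigid}. The latter is false when the two weights are proportional. Is every group in $\SS$ of linear local growth algebraic? A positive answer would have to exclude uniscalar groups of linear local growth, a case of the question in~\cite[\S5]{CM2} whether all closed subgroups of a group in $\SS$ can be unimodular. The results of section~\ref{sec:growth} do not use the hypothesis on the flat-rank, and so are available for this problem.
\end{remark}

\begin{remark}
Closedness of contraction groups is a conclusion of Theorem~\ref{thm:main} rather than a hypothesis. It is natural to ask whether it can replace the growth condition. Is a group in $\SS$ algebraic if all its contraction groups are closed and it has an abelian subgroup of flat-rank two? The lemmas on biadditive maps in section~\ref{sec:field} make no use of growth. What is missing is a replacement for the module $W$ and for the bound in Lemma~\ref{lem:count}.
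\end{remark}

\end{document}
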